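\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the rank of a random subgraph of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the rank of the adjacency matrix $A$ of a random subgraph of the
$n$-cube for all edge probabilities $(\log n)^3/n\le p\le 1-\eps$. With
probability tending to one, the nullity of $A$ is twice the larger of two local
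quantities: the dimensions spanned by the kernel vectors supported on $O(1/p)$
even, respectively odd, vertices. For fixed $p>1-1/\sqrt2$ these are the
numbers of isolated even and odd vertices. Thus $p=1/2$ is the sharp threshold
for invertibility. If the edges are added in random order, then with
probability tending to one $A$ becomes invertible exactly when the last isolated
vertex disappears. At that moment, and for every fixed $p\in(1/2,1)$, the
cokernel of the bipartite adjacency matrix obeys the Cohen--Lenstra law at any
finite set of primes.
\end{abstract}

\section{Introduction and Formulation of Results}

The $n$-cube $Q^n$ has vertex set $\{0,1\}^n$, two vertices being adjacent if
they differ in one coordinate. Its even and odd vertices form two classes $\cE$
and $\cO$ of size $M=2^{n-1}$. We write $G=G(Q^n,p)$ for the subgraph obtained
by keeping the edges independently with probability $p=p(n)$. Isolated vertices
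disappear from $G$ near $p=1/2$. At the same point $G$ becomes connected (Burtin
\cite{Bu}, Erd\H os and Spencer \cite{ES}, Bollob\'as \cite{B83}) and acquires a
perfect matching (Bollob\'as \cite{B90}). Here we ask when its adjacency matrix
becomes invertible, and what the rank is before that.

For random subgraphs of complete and complete bipartite graphs these questions
have been answered. Invertibility in the dense case is due to Koml\'os \cite{Ko}
and to Costello, Tao and Vu \cite{CTV}. Costello and Vu \cite{CV1,CV2} found the
threshold and the rank at logarithmic degrees, and Addario-Berry and Eslava
\cite{AE} proved hitting time theorems. The rank at smaller degrees was
determined in \cite{DGM,GKSS}. These proofs use the fact that any row may meet
any column. In the cube, a row has only $n$ random entries out of $2^{n-1}$,
their positions are prescribed, and there are sets of half the columns which
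meet only a fraction $1/2+O(n^{-1/2})$ of the rows. We know of no earlier proof,
for any fixed $p<1$, that the adjacency matrix of $G$ is typically invertible.

Let $B=(\xi_{uv})_{u\in\cO,\,v\in\cE}$, where $\xi_{uv}=1$ if $uv$ is an edge of
$G$ and $\xi_{uv}=0$ otherwise. The adjacency matrix of $G$ is
\[
A=\begin{pmatrix}0&B\\ B^T&0\end{pmatrix},\qquad\text{so that}\qquad
\dim\ker A=2\dim\ker B=2\dim\ker B^T .
\]
Given $\eps\in(0,1)$, put
\[
K=\max\Bigl\{1,\Bigl\lfloor\frac{(1+\eps)\log2}{\log(1/(1-p))}\Bigr\rfloor\Bigr\}.
\]
Let $k_\cE$ be the dimension of the span of those vectors in $\ker B$ that have
at most $K$ non-zero entries. Define $k_\cO$ in the same way from $B^T$. The
numbers of isolated even and odd vertices of $G$ are denoted by $I_\cE$ and
$I_\cO$.

\begin{remark}
The inequality $\dim\ker A\ge2\max(k_\cE,k_\cO)$ always holds. If $K=1$, then
$k_\cE=I_\cE$ and $k_\cO=I_\cO$.
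\end{remark}

We also study the group $\Gamma=\Z^{\cO}/B\Z^{\cE}$, which is finite exactly when
$A$ is invertible. For a finite non-empty set of primes $P$, the $P$-part of a
finite abelian group is the product of its Sylow $\ell$-subgroups, $\ell\in P$.
If $H$ is a finite abelian group equal to its $P$-part, its Cohen--Lenstra
probability is
\[
\pi_P(H)=\frac1{|\mathrm{Aut}\,H|}\prod_{\ell\in P}\prod_{i\ge1}(1-\ell^{-i}).
\]

\begin{theorem}
Fix $\eps\in(0,1)$. In parts (i)--(iii) assume $(\log n)^3/n\le p\le1-\eps$.

(i) With probability $1-O((np)^{-1/2})$,
\[
\dim\ker A=2\max(k_\cE,k_\cO).
\]

(ii) If $p\ge1-2^{-1/2}+\eps$, then with probability $1-O(n^{-1/2})$,
\[
\operatorname{rank}A=2^n-2\max(I_\cE,I_\cO).
\]
In particular, if $p=\frac12+\frac{y_n}{2n}$ and $y_n\to y\in(-\infty,+\infty]$,
then the probability that $A$ is invertible tends to $\exp(-e^{-y})$.

(iii) Let $p\ge\frac12-O(\frac1n)$, and fix $P$ and $H$ as above. Conditionally
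on $G$ having no isolated vertices, the probability that $\Gamma$ is finite with
$P$-part isomorphic to $H$ tends to $\pi_P(H)$.

(iv) Add the edges of $Q^n$ one by one in uniformly random order, and stop as
soon as no vertex is isolated. With probability tending to one, the adjacency
matrix of the resulting graph is invertible. The probability that its group
$\Gamma$ is finite with $P$-part isomorphic to $H$ tends to $\pi_P(H)$.
\end{theorem}

\begin{remark}
The rank of $B$ is at most the size of a largest matching of $G$. So (iv)
strengthens the hitting time theorem for perfect matchings of \cite{B90}, and
(ii) also gives the matching number.
\end{remark}

\begin{remark}
The constant $1-2^{-1/2}$ in (ii) is best possible. Split $\cE$ into $M/2$ pairs
at distance two. Independently for each pair, with probability
$p^2(1-p)^{2n-2}$ both vertices are leaves attached to a prescribed common
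neighbour. For fixed $p<1-2^{-1/2}$ such pairs exist with probability tending to
one, in both classes, and each gives an additional kernel vector. Some upper
bound on $p$ is needed as well, since $Q^n$ itself is singular for even $n$.
\end{remark}

\begin{remark}
The Cohen--Lenstra law is due to Friedman and Washington \cite{FW} for
Haar-distributed $\ell$-adic matrices, and to Wood \cite{W} for general
independent entries; see also \cite{NW}. Prescribed zeros were studied by Kang,
Lee and Yu \cite{KLY} and by M\'esz\'aros \cite{Me}. Their patterns with
logarithmically many random entries per row have Haar-distributed entries. Parts
(iii) and (iv) treat such a pattern with $0/1$ entries, down to the moment at
which the last zero row or column disappears.
\end{remark}

\begin{remark}
The main step is to show that every kernel vector is either a sum of local ones
or is spread over almost the whole cube. The plan of excluding small supports
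modulo a prime and large ones by anticoncentration follows Ferber, Kwan and
Sauermann \cite{FKS}. On the cube, our bound for the expected number of kernel
vectors modulo $\ell$ with a given support is a polymer weight of the
positive-temperature hard-core model of Kronenberg and Spinka \cite{KS}, at
fugacity $\ell-1$. As in \cite{KS,GKSW}, we sum these weights by combining
Sapozhenko's approximation method \cite{Sa} with a comparison to $K_{n,n}$ that
goes back to Kahn \cite{Ka}. The estimates of \cite{KS} require
$p\ge Cn^{-1/3}\log n$. To reach $(\log n)^3/n$ we use an isoperimetric
inequality, Lemma 7, derived from that of Talagrand \cite{Ta}; see \cite{KP} for
inequalities of a similar mixed type. The passage from $\Q$ to $\F_\ell$ is made
by a valuation argument in Lemma 2.
\end{remark}

All limits are taken as $n\to\infty$, and $n$ is assumed large. The letters
$c,C$ denote positive constants. They, and the constants in $O(\cdot)$, may
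depend on $\eps$ and on the other fixed parameters, but not on $n$ or $p$.

We prove the Theorem in Section 2, using three auxiliary lemmas that are
postponed to Section 3. Section 4 lists some open questions.

\section{Proof of Theorem}

Distances and neighbourhoods $N(\cdot)$ always refer to the full cube. We call
the odd vertices \emph{rows}, and put $d_S(u)=|N(u)\cap S|$ for $S\subset\cE$
and $u\in\cO$. A set $S\subset\cE$ is \emph{linked} if it is connected when
vertices at distance two are joined. Every set splits into linked components,
which have disjoint neighbourhoods. Hence, over any field, the restriction of a
kernel vector of $B$ to a linked component of its support is again a kernel
vector.

By regularity $|N(S)|\ge|S|$. Since two vertices have at most two common
neighbours,
\begin{equation}\label{unique}
\#\{u:\ d_S(u)=1\}\ge|S|\,\bigl(n-2(|S|-1)\bigr).
\end{equation}
We use two standard counting bounds. A vertex of a graph of maximum degree
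$\Delta$ lies in at most $(e\Delta)^s$ connected sets of size $s$. Also
$\sum_{i\le s}\binom Ni\le(eN/s)^s$ for real $1\le s\le N$.

Fix a prime $\ell$ and set
\begin{gather*}
\lambda=\ell-1,\qquad \alpha=\frac{\eps}{4\ell^2},\qquad \theta=1-4\alpha p,\\
m=\Bigl\lfloor\frac{\eps n}{12\ell}\Bigr\rfloor,\qquad
\eta=(\log n)^{-1/4},\qquad \gamma=\frac{(\log n)^{5/2}}n .
\end{gather*}
Let $\kappa\in(0,1/4)$ be any constant so small that
$4\kappa\log\frac{e\lambda}{4\kappa}\le\alpha/4$. We call $S\subset\cE$
\emph{spread} if $d_S(u)\ge\kappa n$ for all but at most $\eta M$ rows $u$. A
superset of a spread set is spread. Counting edges shows that a spread set has
at least $\kappa M/2$ elements. The same definitions apply to subsets of $\cO$,
with the two classes interchanged.

Finally, put
\[
w(d)=\frac{1+\lambda\theta^d}{\ell},\qquad \sigma(d)=\min(1,pd),\qquad
\omega(S)=\lambda^{|S|}\prod_{u\in\cO}w(d_S(u)).
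\]
The function $w$ is decreasing, $w(0)=1$, and
$w(d)\le1-\frac12(1-e^{-4\alpha pd})$. It follows that
\begin{equation}\label{w}
1/\ell\le w(d)\le e^{-\alpha\sigma(d)},\qquad w(d+a)\ge\theta^aw(d).
\end{equation}
For integers $q\ge2$ and $j\not\equiv0\pmod q$ we have
\begin{equation}\label{char}
|1-p+pe^{2\pi ij/q}|=\bigl(1-2p(1-p)(1-\cos\tfrac{2\pi j}q)\bigr)^{1/2}
\le1-\eps p/q^2 .
\end{equation}
So if $x\in\F_\ell^{\cE}$ has $d$ non-zero entries on $N(u)$, Fourier inversion
gives
\begin{equation}\label{row}
\Bigl|\Pr\bigl((Bx)_u=0\bigr)-\frac1\ell\Bigr|\le\frac\lambda\ell\,\theta^d,
\qquad\text{and thus}\qquad \Pr\bigl((Bx)_u=0\bigr)\le w(d).
\end{equation}

We first dispose of small supports.

\begin{lemma}
With probability $1-O(e^{-cn})$ there is no kernel vector of $B$, over any
field, whose support is linked and has size in $(K,m]$.
\end{lemma}

\begin{proof}
If $S$ is the support of a kernel vector and $d_S(u)=1$, then the edge from $u$
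to $S$ is absent from $G$. Put $\beta=\log(1/(1-p))$, so that
$\beta n\ge(\log n)^3$. By \eqref{unique}, supports of size $s\in(K,m]$ occur
with probability at most
\[
M(en^2)^se^{-\beta s(n-2s)}\le Me^{-(1-\eps/3)\beta sn}\le2^{-\eps n/3}.
\]
The last step uses $\beta s>(1+\eps)\log2$. Now sum over $s$.
\end{proof}

A rational kernel vector with large support may reduce modulo $\ell$ to a vector
with small support. The following notion gets around this. We call a linked set
$Z\subset\cE$ \emph{admissible} if there are a set $X\subset Z$, all of whose
linked components have at most $m$ elements, and a vector
$z\in(\F_\ell\setminus\{0\})^{Z\setminus X}$, such that every $u\in N(Z)$
satisfies one of the following conditions:

(a) $G$ has no edge from $u$ to $X$, and $\sum_{v\in Z\setminus X}\xi_{uv}z_v=0$
in $\F_\ell$;

(b) $G$ has at least two edges from $u$ to $X$.

\begin{lemma}
Let $x$ be a kernel vector of $B$ over $\Q$ or over $\F_\ell$. If its support $S$
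has a linked component with more than $m$ elements, then $S$ contains an
admissible set with more than $m$ elements.
\end{lemma}

\begin{proof}
Over $\F_\ell$, take that component as $Z$, with $X=\emptyset$ and $z=x|_Z$.

Over $\Q$, we may assume that $x$ is an integer vector. Let $S_j$ be the set of
$v$ such that $\ell^{j+1}$ does not divide $x_v$. Then
$\emptyset=S_{-1}\subset S_0\subset\cdots$, and $S_j=S$ for large $j$. Take the
least $j$ for which $S_j$ has a linked component $Z$ with more than $m$
elements. Put $X=Z\cap S_{j-1}$, and $z_v=x_v/\ell^j\bmod\ell$ for
$v\in Z\setminus X$. The components of $X$ have at most $m$ elements by the
choice of $j$.

Let $u\in N(Z)$. Its neighbours outside $Z$ are not in $S_j$, so their entries
are divisible by $\ell^{j+1}$. If $G$ had exactly one edge from $u$ to $X$, then
$(Bx)_u$ would not be divisible by $\ell^j$, which is impossible. If $G$ has no
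such edge, we divide the equation $(Bx)_u=0$ by $\ell^j$ and obtain (a).
\end{proof}

\begin{lemma}
A fixed linked set $Z$ is admissible with probability at most
$e^{|N(Z)|/n}\omega(Z)$.
\end{lemma}

\begin{proof}
Fix $X$ and $z$. Consider a row $u$ with $d_X(u)=a$ and $d_{Z\setminus X}(u)=d$.
By \eqref{row} and \eqref{w}, condition (a) has probability at most
\[
(1-p)^aw(d)\le\Bigl(\frac{1-p}\theta\Bigr)^aw(a+d)\le e^{-pa/2}\,w(d_Z(u)),
\]
because $\theta\ge1-p/4$. Condition (b) is impossible for $a\le1$. For $a\ge2$
it has probability at most $pa\le\ell pa\,w(d_Z(u))$. Thus the probability that
$u$ satisfies (a) or (b) is at most $w(d_Z(u))$ times $1$, $e^{-p/2}$ or
$e^{\ell pa}$, according as $a=0$, $a=1$ or $a\ge2$.

Two vertices of $X$ have at most two common neighbours, and none unless they lie
in the same component. Therefore
\[
\sum_{u:\,d_X(u)\ge2}d_X(u)\le\sum_ud_X(u)(d_X(u)-1)\le2m|X|,
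\]
and at least $(n-2m)|X|$ rows have $d_X(u)=1$. The rows are independent, and
$(2\ell+1)m\le n/4$. So the pair $(X,z)$ has the required property with
probability at most
\[
e^{-p(n-2m)|X|/2+2\ell pm|X|}\prod_uw(d_Z(u))\le e^{-pn|X|/4}\prod_uw(d_Z(u)).
\]
Summing over $z$ and $X$ gives the bound $(1+e^{-pn/4})^{|Z|}\omega(Z)$. It
remains to note that $e^{-pn/4}\le1/n$ and $|Z|\le|N(Z)|$.
\end{proof}

To sum the weights $\omega(S)$, we group the sets $S$ by a rough approximation.

\begin{lemma}
For each $g\ge n$ there is a family of at most $M\exp(Cg(\log n)^2/n)$ pairs
$(\Omega,F)$, where $\Omega\subset\cE$, $F\subset\cO$ and $|\Omega|\le ng$, with
the following property. For every linked $S\subset\cE$ with $|N(S)|=g$, some pair
of the family satisfies
\begin{equation}\label{approx}
S\subset\Omega,\qquad d_S(u)\ge\kappa n\ \text{ for }u\in F,\qquad
d_S(u)\le4\kappa n\ \text{ for }u\notin F.
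\end{equation}
\end{lemma}

\begin{proof}
Let $S_0$ be a maximal subset of $S$ whose elements have pairwise disjoint
neighbourhoods. Then $|S_0|\le g/n$. Let $\Omega$ consist of the even vertices
within distance two of $S_0$. Then $S\subset\Omega$ and
$|\Omega|\le n^2|S_0|\le ng$. Since $S$ is linked, $S_0$ is connected when
vertices at distance at most six are joined. So there are at most
$M\exp(Cg\log n/n)$ possibilities for $S_0$, and hence for $\Omega$.

Form $S_1$ by keeping the elements of $S$ independently with probability
$r=3\log n/(\kappa n)$. Let $F_1=\{u:d_{S_1}(u)\ge6\log n\}$. Call $u$ an
\emph{error} if $u\in F_1$ and $d_S(u)<\kappa n$, or if $u\notin F_1$ and
$d_S(u)>4\kappa n$. All errors lie in $N(S)$. By Chernoff's inequality each row
is an error with probability at most $1/n$. By Markov's inequality some outcome
has $|S_1|\le3rg$ and at most $3g/n$ errors.

For this outcome let $F$ be the symmetric difference of $F_1$ and the set of
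errors. Then \eqref{approx} holds. The set $F$ is determined by
$S_1\subset\Omega$ and by the errors, which lie in $N(\Omega)$. Since
$|N(\Omega)|\le n^2g$, for given $\Omega$ there are at most
\[
(en/3r)^{3rg}\,(en^3/3)^{3g/n}\le\exp(Cg(\log n)^2/n)
\]
possibilities for $F$.
\end{proof}

\begin{lemma}
For each $g\ge n$, the sum of $\omega(S)$ over the linked sets $S\subset\cE$
that are not spread and have $|N(S)|=g$ is at most $Me^{-\alpha\gamma g/4}$.
\end{lemma}

\begin{proof}
Fix a pair $(\Omega,F)$ from Lemma 4, and consider only those sets $S$ in the sum
that satisfy \eqref{approx}. We may assume that there is at least one. Then
$F\subset N(\Omega)$ and $|F|\le g\le M$. Also $M-|F|>\eta M$, because $S$ is not
spread. We split the sum according to the size of
\[
\Lambda(S)=\sum_{u\notin F}\sigma(d_S(u)).
\]

\emph{Case 1: $\Lambda(S)>\gamma g$.} For $u\in N(\Omega)$ and
$Y\subset N(u)\cap\Omega$ with $|Y|=d$, define
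\[
f_u(Y)=\begin{cases}
\lambda^{d/n}\,w(d)\,\mathbf 1_{\{d\ge\kappa n\}},&u\in F,\\
\lambda^{d/n}\,w(d)\,e^{\alpha\sigma(d)/2}\,\mathbf 1_{\{d\le4\kappa n\}},&u\notin F.
\end{cases}
\]
If $S$ satisfies \eqref{approx}, then
$\prod_uf_u(S\cap N(u))=\omega(S)e^{\alpha\Lambda(S)/2}$.

For $u\in F$, using $pn\ge(\log n)^3$, we get
\[
\sum_Yf_u(Y)^n\le(1+\lambda)^nw(\kappa n)^n=(1+\lambda\theta^{\kappa n})^n
\le1+n^{-2}.
\]
For $u\notin F$ we use \eqref{w}, and treat $d=0$, $1\le d\le1/p$ and
$1/p<d\le4\kappa n$ separately. By the choice of $\kappa$,
\[
\sum_Yf_u(Y)^n\le1+\sum_{d\ge1}\bigl(\lambda ne^{-\alpha pn/2}\bigr)^d
+\Bigl(\frac{e\lambda}{4\kappa}\Bigr)^{4\kappa n}e^{-\alpha n/2}\le1+n^{-2}.
\]
Each element of $\Omega$ lies in exactly $n$ of the sets $N(u)\cap\Omega$. So
Lemma 8(a) gives
\[
\sum_S\omega(S)e^{\alpha\Lambda(S)/2}\le(1+n^{-2})^{|N(\Omega)|/n}\le e^{g/n}.
\]
The sets of Case 1 therefore contribute at most $\exp(g/n-\alpha\gamma g/2)$.

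\emph{Case 2: $\Lambda(S)\le\gamma g$.} Put $R=F\cup\{u:d_S(u)\ge1/p\}$. Each row
of $R\setminus F$ lies in $N(\Omega)$ and contributes $1$ to $\Lambda(S)$. So
$|R\setminus F|\le\gamma g$, and there are at most $\exp(4\gamma g\log n)$
possibilities for $R$. Fix one that occurs.

For $v\in\cE$ let $j_v=|N(v)\setminus R|$. Put
$\delta=\gamma/p\le(\log n)^{-1/2}$. Rows outside $R$ have
$\sigma(d_S(u))=p\,d_S(u)$, so
\begin{equation}\label{few}
\sum_{v\in S}j_v=\sum_{u\notin R}d_S(u)\le\Lambda(S)/p\le\delta g .
\end{equation}
In particular $|N(S)\setminus R|\le\delta g$. Hence
\begin{equation}\label{R}
|R|\ge g/2,\qquad M-|R|\ge\eta M-\gamma g\ge\eta M/2 .
\end{equation}

Keeping only the factors of $\omega(S)$ with $u\in F$, we find
\[
\omega(S)\le\lambda^{|S|}w(\kappa n)^{|F|}
\le\lambda^{|S|}\ell^{\gamma g-|R|}e^{g/n}.
\]
Multiply the right side by $\exp\bigl((\delta g-\sum_{v\in S}j_v)/\sqrt n\bigr)$,
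which is at least one by \eqref{few}, and sum over all $S\subset\Omega$. Since
$|R|=\sum_{v\in\cE}(n-j_v)/n$, the sets with this $R$ contribute at most
\begin{equation}\label{prod}
\ell^{\gamma g}e^{g/n+\delta g/\sqrt n}\prod_{v\in\cE}\phi_v,\qquad
\phi_v=\ell^{-(n-j_v)/n}\bigl(1+\lambda e^{-j_v/\sqrt n}\,\mathbf 1_{\{v\in\Omega\}}\bigr).
\end{equation}
Define
\begin{equation}\label{psi}
\psi(j)=\sqrt j\quad(0\le j\le n/2),\qquad
\psi(j)=(n-j)/\sqrt n\quad(n/2<j\le n).
\end{equation}
We claim that
\begin{equation}\label{phi}
\phi_v\le\exp\Bigl(-\frac{\psi(j_v)}{8\sqrt n}+n^{-2}\mathbf 1_{\{v\in\Omega\}}\Bigr).
\end{equation}
Write $j=j_v$. For $y\ge0$ we have
\[
(1+\lambda e^{-y})/\ell\le1-(1-e^{-y})/2\le e^{-\min(y,1)/4}.
\]
There are four ranges of $j$:
\begin{itemize}
\item If $j\le\sqrt n$, then
$\phi_v\le\ell^{j/n}e^{-j/(4\sqrt n)}\le e^{-j/(8\sqrt n)}$, and $j\ge\psi(j)$.
\item If $\sqrt n<j\le n^{3/4}$, then
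$\phi_v\le\ell^{n^{-1/4}}e^{-1/4}\le e^{-1/8}$, and $\psi(j)\le\sqrt n$.
\item If $n^{3/4}<j\le n/2$, then $\phi_v\le\ell^{-1/2}(1+o(1))\le e^{-1/8}$, and
again $\psi(j)\le\sqrt n$.
\item If $j>n/2$, then $\ell^{-(n-j)/n}=\ell^{-\psi(j)/\sqrt n}$ and
$\lambda e^{-j/\sqrt n}\le n^{-2}$.
\end{itemize}
This proves \eqref{phi}.

By Lemma 7 and \eqref{R}, $\sum_v\psi(j_v)\ge c\eta g$. We insert \eqref{phi} in
\eqref{prod}, use $|\Omega|\le ng$, and sum over $R$. The sets of Case 2
contribute at most
\[
\exp\Bigl(4\gamma g\log n+\gamma g\log\ell+\frac{2g}n+\frac{\delta g}{\sqrt n}
-\frac{c\eta g}{8\sqrt n}\Bigr)\le e^{-\gamma g},
\]
because $\delta=o(\eta)$ and $\gamma\log n=o(\eta/\sqrt n)$.

Finally we add the two cases and multiply by the number of pairs $(\Omega,F)$.
As $(\log n)^2/n=o(\gamma)$, the lemma follows.
\end{proof}

\begin{lemma}
With probability $1-O(e^{-cn})$ the following holds for every kernel vector $x$
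of $B$ or $B^T$, over $\Q$ or over $\F_\ell$. Either the support of $x$ is
spread, or all of its linked components have at most $K$ elements.
\end{lemma}

\begin{proof}
A reflection of the cube exchanges $\cE$ and $\cO$, so it suffices to treat $B$.
Lemma 1 excludes components of size in $(K,m]$. Suppose that a support which is
not spread has a component with more than $m$ elements. By Lemma 2 it contains an
admissible set $Z$ with $|Z|>m$, and $Z$ is not spread. Applying \eqref{unique}
to $m+1$ elements of $Z$ gives $|N(Z)|\ge mn/2$. By Lemmas 3 and 5, such a set
exists with probability at most
\[
\sum_{mn/2\le g\le M}Me^{g/n-\alpha\gamma g/4}
\le M^2\exp\bigl(-cn(\log n)^{5/2}\bigr)\le e^{-n}.\qedhere
\]
\end{proof}

We can now prove the four parts of the Theorem. We write $B^{(u)}$ for $B$ with
row $u$ deleted, and $\cN$ for the event that $G$ has no isolated vertices.

\medskip\noindent\textbf{Parts (i) and (ii).}
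Take $\ell=2$. Real and rational kernels have the same dimensions, so we work
over $\Q$. Let $S\subset\cE$ and $T\subset\cO$ be the unions of the supports of
all vectors in $\ker B$ and in $\ker B^T$. Each of them is the support of a
single kernel vector, since $\Q$ is infinite.

Assume the conclusion of Lemma 6. If $S$ is not spread, then its linked
components have at most $K$ elements. Every vector of $\ker B$ is the sum of its
restrictions to these components, so $\dim\ker B=k_\cE$. Likewise, if $T$ is not
spread, then $\dim\ker B^T=k_\cO$. In either case the formula in (i) follows from
Remark 1.

It remains to bound the probability that both $S$ and $T$ are spread. On that
event at least $\kappa M/2-\eta M\ge\kappa M/4$ rows $u$ satisfy
\begin{equation}\label{both}
u\in T,\qquad d_S(u)\ge\kappa n .
\end{equation}
Fix $u$. Choose, as a function of $B^{(u)}$ alone, a vector $x\in\ker B^{(u)}$
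whose support contains those of all vectors in $\ker B^{(u)}$. If $u\in T$, then
row $u$ is a combination of the other rows, and $\ker B^{(u)}=\ker B$. So
\eqref{both} implies that $x$ has at least $\kappa n$ non-zero entries on $N(u)$
and that $\sum_v\xi_{uv}x_v=0$. Row $u$ is independent of $x$, and
$\min(p,1-p)\ge\eps p$. By Lemma 8(b), \eqref{both} has probability
$O((np)^{-1/2})$. Markov's inequality for the number of rows satisfying
\eqref{both} completes the proof of (i).

In the range of (ii), apply (i) with $\eps$ replaced by a constant so small that
$K=1$. This gives the formula for the rank. In particular, $A$ is invertible with
probability $\Pr(\cN)+o(1)$. The last assertion of (ii) now follows from the
classical Poisson limit for the number of isolated vertices \cite{ES,B83}:
\begin{equation}\label{poisson}
\Pr(\cN)\to\exp(-e^{-y})\qquad\text{if }p=\tfrac12+\tfrac{y_n}{2n},\quad y_n\to y .
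\end{equation}

\medskip\noindent\textbf{Part (iii).}
Here $K=1$, and $\Pr(\cN)$ is bounded away from zero by \eqref{poisson}. Put
$q=|H|\prod_{\ell\in P}\ell$. By the structure theorem for abelian groups,
$\Gamma$ is finite with $P$-part isomorphic to $H$ if and only if
$\Gamma/q\Gamma\cong H$.

Choose one $\kappa$ that is valid for all $\ell\in P$, and write $\ker_\ell$ for
the kernel over $\F_\ell$. Let $\cG$ be the event that, for all $\ell\in P$, every
non-zero vector of $\ker_\ell B$ and of $\ker_\ell B^T$ has spread support. A
kernel vector with one non-zero entry corresponds to an isolated vertex. So Lemma
6 gives $\Pr(\cN\setminus\cG)=o(1)$. We call a vector \emph{rich at $u$} if it has
at least $\kappa n$ non-zero entries on $N(u)$.

We first show that for $\ell\in P$ and fixed $J\ge1$,
\begin{equation}\label{tight}
\Pr\bigl(\cG,\ \dim\ker_\ell B\ge J\bigr)\le\frac4\kappa\,\ell^{-J}+o(1).
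\end{equation}
On this event choose a $J$-dimensional subspace of $\ker_\ell B$. For all but
$\ell^J\eta M$ rows $u$, all of its non-zero vectors are rich at $u$. Since
$\ker_\ell B^T\ne0$, at least $\kappa M/2$ rows are combinations of the other rows
modulo $\ell$. Hence at least $\kappa M/4$ rows $u$ have both of the following
properties:
\begin{itemize}
\item $\ker_\ell B^{(u)}$ contains a $J$-dimensional subspace all of whose
non-zero vectors are rich at $u$;
\item row $u$ is orthogonal to $\ker_\ell B^{(u)}$.
\end{itemize}
The first property depends only on $B^{(u)}$. Given $B^{(u)}$ with that property,
the second has probability at most $\ell^{-J}+o(1)$ by Lemma 9. Markov's
inequality gives \eqref{tight}.

Now fix $t\ge1$. Choose rows $u_1,\dots,u_t$ uniformly, independently of each
other and of $G$. They are distinct with probability $1-o(1)$, and we discard the
opposite event. Let $B_0$ be $B$ with these rows deleted. Let $\cN_0$ be the event
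that $B_0$ has no zero row or column. Then
\[
\Pr(\cN\,\triangle\,\cN_0)\le t(1-p)^n+tn(1-p)^{n-t}=o(1).
\]
We exclude two bad subevents of $\cN_0$. Both are determined by the $u_i$ and
$B_0$.

Let $\cB_1$ be the event that $\cN_0$ holds and the rows of $B_0$ are dependent
modulo some $\ell\in P$. Then some non-zero vector of $\ker_\ell B^T$ vanishes at
all the $u_i$. A fixed vector with spread support does so with probability at
most $(1-\kappa/2)^t$. By \eqref{tight},
\[
\limsup_{n\to\infty}\Pr(\cB_1)\le\rho_t:=\inf_{J\ge1}\sum_{\ell\in P}
\Bigl(\frac4\kappa\ell^{-J}+\ell^J(1-\kappa/2)^t\Bigr),
\]
and $\rho_t\to0$ as $t\to\infty$.

Let $\cB_2$ be the event that $\cN_0$ holds and, for some $\ell\in P$ and some
$i$, a non-zero $x\in\ker_\ell B_0$ is not rich at $u_i$. By \eqref{row}, a row on
whose neighbourhood $x$ has $d$ non-zero entries is orthogonal to $x$ with
probability at least $\max\{(1-p)^d,\ \ell^{-1}-\theta^d\}$. This is at least a
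constant $c>0$ not depending on $d$. So, given the $u_i$ and $B_0$ in $\cB_2$,
with probability at least $c^t$ the vector $x$ lies in $\ker_\ell B$. On the other
hand, $u_i$ is independent of $B$, and a fixed vector with spread support fails to
be rich at $u_i$ with probability at most $\eta$. Therefore, for every fixed $J$,
\[
c^t\Pr(\cB_2)\le\sum_{\ell\in P}\Bigl(\frac4\kappa\ell^{-J}+t\ell^J\eta\Bigr)+o(1).
\]
Letting $n\to\infty$ and then $J\to\infty$, we obtain $\Pr(\cB_2)=o(1)$.

Condition on $u_1,\dots,u_t$ and $B_0$ in $\cN_0\setminus(\cB_1\cup\cB_2)$. The
invariant factors of $B_0$ are coprime to $q$. By the Smith normal form,
$(\Z/q)^{\cE}$ has a basis whose first $M-t$ vectors are mapped by $B_0$ to a basis
of $(\Z/q)^{M-t}$, and whose last vectors $x^{(1)},\dots,x^{(t)}$ are mapped to
zero. It follows that $\Gamma/q\Gamma$ is isomorphic to the cokernel of the
$t\times t$ matrix
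\[
Y=\bigl((Bx^{(j)})_{u_i}\bigr)_{i,j\le t}
\]
over $\Z/q$.

The rows of $Y$ are conditionally independent. Modulo each $\ell\in P$, every
non-trivial combination of the $x^{(j)}$ is a non-zero vector of $\ker_\ell B_0$,
and so is rich at every $u_i$. By Lemma 9, the conditional law of $Y$ is within
$o(1)$ of the uniform law in total variation.

Let $\pi^{(t)}$ be the probability that a uniform $t\times t$ matrix over $\Z/q$
has cokernel isomorphic to $H$. We have shown that
\[
\limsup_{n\to\infty}\bigl|\Pr(\cN,\ \Gamma/q\Gamma\cong H)-\pi^{(t)}\Pr(\cN)\bigr|
\le\rho_t .
\]
By Lemma 8(c) and the Chinese remainder theorem, $\pi^{(t)}\to\pi_P(H)$. Letting
$t\to\infty$ proves (iii).

\medskip\noindent\textbf{Part (iv).}
Give the edges independent uniform labels in $[0,1]$, and let $G_p$ consist of the
edges with label at most $p$. Let $\tau$ be the least $p$ for which $G_p$ has no
isolated vertices. The graph in (iv) is $G_\tau$. Fix $D>0$ and let
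$\cI=[\frac12-\frac Dn,\frac12+\frac Dn]$.

An edge has label $\tau$ exactly when the graph obtained on its arrival has no
isolated vertices and one of its endpoints has degree one there. Let $L$ be the
number of edges with an endpoint of degree one. Conditioning on the label of each
edge in turn, we get for any set of graphs $\cA$
\begin{equation}\label{hit}
\Pr(\tau\in\cI,\ G_\tau\in\cA)=\int_{\cI}\E_p\bigl[L\,\mathbf 1_{\cN\cap\cA}\bigr]\,
\frac{dp}p .
\end{equation}

For $p\in\cI$, the number of vertices of degree one has mean
$\mu(p)=2^nnp(1-p)^{n-1}=O(n)$. Degrees of non-adjacent vertices are independent,
and two adjacent vertices both have degree one with probability at most
$n^2(1-p)^{2n-3}$. So the variance of this number is at most $\mu(p)+o(1)$. It
differs from $L$ by the number of isolated edges, whose mean is $o(1)$. Thus
$\E_p|L-\mu(p)|=O(\sqrt n)$. Since $\cI$ has length $O(1/n)$, the right side of
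\eqref{hit} equals
\[
\int_{\cI}\mu(p)\,{\Pr}_p(\cN\cap\cA)\,\frac{dp}p+O(n^{-1/2}),
\]
and $\int_{\cI}\mu(p)\,dp/p=O(1)$.

Suppose that $\Pr_p(\cA\mid\cN)\to\rho$ uniformly in $p\in\cI$. Comparing with the
same formula for the set of all graphs, we find
\[
\Pr(\tau\in\cI,\ G_\tau\in\cA)=\rho\Pr(\tau\in\cI)+o(1).
\]
By \eqref{poisson}, $\lim_n\Pr(\tau\in\cI)$ tends to one as $D\to\infty$. Hence
$\Pr(G_\tau\in\cA)\to\rho$.

Parts (ii) and (iii) hold for every sequence $p(n)\in\cI$, and therefore uniformly
on $\cI$. They verify the assumption for the two events in (iv), with $\rho=1$ and
$\rho=\pi_P(H)$. This completes the proof of the Theorem. \qed

\section{Auxiliary Results}

The first lemma is the isoperimetric inequality used in Lemma 5. We deduce it from
a theorem of Talagrand \cite{Ta}. For $W\subset\{0,1\}^n$ and $y\in W$, let $h(y)$
be the number of neighbours of $y$ outside $W$. Then, with an absolute constant
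$c_0>0$,
\begin{equation}\label{tal}
\sum_{y\in W}\sqrt{h(y)}\ge c_0\,|W|\bigl(1-2^{-n}|W|\bigr).
\end{equation}

\begin{lemma}
Let $R\subset\cO$, let $j_v=|N(v)\setminus R|$ for $v\in\cE$, and let $\psi$ be as
in \eqref{psi}. Then
\[
\sum_{v\in\cE}\psi(j_v)\ge\frac{c_0}{10}\,\frac{|R|\,(M-|R|)}M .
\]
\end{lemma}

\begin{proof}
Let $U=\{v\in\cE:j_v\le n/2\}$ and $W=R\cup U$. Since $|W|\ge|R|$ and
$2M-|W|\ge M-|R|$, the right side of \eqref{tal} is at least
$c_0|R|(M-|R|)/(2M)$. It suffices to bound the left side by $5\sum_v\psi(j_v)$.

For $v\in U$ we have $\sqrt{h(v)}=\psi(j_v)$.

For $u\in R$ with $h(u)\ge n/4$ we have $\sqrt{h(u)}\le2h(u)/\sqrt n$. Counting the
edges between $R$ and $\cE\setminus U$ gives
\[
\sum_{u\in R}h(u)=\sum_{v\in\cE\setminus U}(n-j_v).
\]
So these vertices contribute at most $2\sum_{v\in\cE\setminus U}\psi(j_v)$.

Finally let $u\in R$ and $1\le h=h(u)<n/4$. Write $e_1,\dots,e_n$ for the unit
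vectors, with addition modulo two. Let $T$ be the set of the $h$ directions $i$
with $u+e_i\notin U$. For $k\notin T$ put
\[
h_k=\#\{i\in T:\ u+e_i+e_k\notin R\}.
\]
Then $u+e_k\in U$ and $h_k\le\min(h,j_{u+e_k})$. For each $i\in T$, more than $n/2$
directions $k$ satisfy $u+e_i+e_k\notin R$, and fewer than $n/4$ of them lie in
$T$. Hence $\sum_{k\notin T}h_k\ge hn/4$, and
\[
\sum_{v\in N(u)\cap U}\sqrt{j_v}\ \ge\ \sum_{k\notin T}\sqrt{h_k}\ \ge\
\frac1{\sqrt h}\sum_{k\notin T}h_k\ \ge\ \frac n4\sqrt h .
\]
When we sum over $u$, each $v\in U$ is counted at most $n$ times. So these vertices
contribute at most $4\sum_{v\in U}\psi(j_v)$. Adding the three contributions proves
the lemma.
\end{proof}

Next we state the other known results that were used.

\begin{lemma}
(a) \textup{(Finner \cite{Fi}.)} Let $(\Omega_u)$ be a finite family of subsets of a
finite set $\Omega$, such that each element lies in exactly $n$ of them. Let $f_u$
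be a non-negative function on the subsets of $\Omega_u$. Then
\[
\sum_{S\subset\Omega}\prod_uf_u(S\cap\Omega_u)\le
\prod_u\Bigl(\sum_{Y\subset\Omega_u}f_u(Y)^n\Bigr)^{1/n}.
\]

(b) \textup{(Kolmogorov--Rogozin \cite{Ro}.)} If $X_1,\dots,X_d$ are independent real
random variables with $\sup_z\Pr(X_i=z)\le1-\rho$ for all $i$, then
$\sup_z\Pr(\sum_iX_i=z)\le C(\rho d)^{-1/2}$, where $C$ is an absolute constant.

(c) \textup{(Friedman--Washington \cite{FW}.)} Let $H$ be a finite abelian
$\ell$-group. The cokernel of a Haar-distributed $t\times t$ matrix over the
$\ell$-adic integers is isomorphic to $H$ with probability tending to
$\pi_{\{\ell\}}(H)$ as $t\to\infty$.
\end{lemma}

The last lemma is a standard character estimate.

\begin{lemma}
Fix $q\ge2$, $t\ge1$ and $\kappa>0$, and let $1/3\le p\le1-\eps$. Let $u\in\cO$, and
let $x^{(1)},\dots,x^{(t)}\in(\Z/q)^{\cE}$ be non-random. Suppose that, modulo each
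prime $\ell$ dividing $q$, every non-trivial linear combination of these vectors
has at least $\kappa n$ non-zero entries on $N(u)$. Then
$\bigl((Bx^{(j)})_u\bigr)_{j\le t}$ takes each value in $(\Z/q)^t$ with probability
$q^{-t}+O(e^{-cn})$.
\end{lemma}

\begin{proof}
Let $s\in(\Z/q)^t$ be non-zero, and put $y=\sum_js_jx^{(j)}$. Some multiple of $s$
has prime order $\ell$. It therefore equals $(q/\ell)s'$ with
$s'\not\equiv0\pmod\ell$. Wherever $\sum_js'_jx^{(j)}$ is non-zero modulo $\ell$, the
vector $y$ is non-zero modulo $q$. So $y$ has at least $\kappa n$ non-zero entries
on $N(u)$. By \eqref{char},
\[
\bigl|\E\,e^{2\pi i(By)_u/q}\bigr|\le(1-\eps p/q^2)^{\kappa n}\le e^{-cn}.
\]
Fourier inversion on $(\Z/q)^t$ finishes the proof.
\end{proof}

\section{Concluding Remarks}

Our argument does not cover average degrees below $(\log n)^3$. For $p=c/n$ the
supports of the local kernel vectors no longer split into small linked components.
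An exact formula for the rank in that regime would be the analogue for the cube of
the theorem of Glasgow, Kwan, Sah and Sawhney \cite{GKSS}.

For fixed $p\in(1/2,1)$, the Theorem bounds the probability that $A$ is singular by
$O(n^{-1/2})$. We expect the true value to be $(1+o(1))2^n(1-p)^n$, the probability
of an isolated vertex. Two further questions remain open: how small the least
singular value of $A$ typically is, and how quickly $p$ may tend to one, for even
$n$, before $A$ becomes singular again.

\end{document}
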